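\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\bbZ{\mathbb Z}
\newcommand\bbQ{\mathbb Q}
\newcommand\cA{\mathcal A}
\newcommand\cK{\mathcal K}
\newcommand\cL{\mathcal L}
\newcommand\ee{\mathbf e}
\newcommand\bi{\mathbf i}
\newcommand\one{\mathbf 1}
\newcommand\mean[1]{\langle#1\rangle}
\newcommand\diam{\operatorname{diam}}
\newcommand\df{\operatorname{def}}
\newcommand\val{\operatorname{val}}
\newcommand\First{\mathrm{First}}
\newcommand\Last{\mathrm{Last}}
\newcommand\Eq{\mathrm{Eq}}
\newcommand\Succ{\mathrm{Succ}}

\begin{document}
\title[The possible efficiencies of a covering]{On the possible efficiencies of covering by translates of a finite set}
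\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\kappa(S)$ be the average number of times a point is covered in a thinnest covering of $\bbZ^d$ by translates of a finite set $S$. It has been asked whether $\kappa(S)$ is always rational. We determine exactly which numbers occur: they are the reals $x\ge1$ that can be approximated from above, to within $1/n$, in nondeterministic time polynomial in $n$. Every algebraic number $x\ge1$ occurs already in $\bbZ^2$. So in the plane, in contrast to tilings, no optimal covering need be periodic; comparing $\kappa(S)$ with a fixed rational greater than $1$ is also undecidable there. In $\bbZ$, the shortest period of an optimal covering can be exponential in the diameter of $S$, even when $|S|$ is bounded. These results answer questions of Schmidt and Tuller and of Bollob\'as, Janson and Riordan.
\end{abstract}

\maketitle

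\section{Introduction}\label{Sintro}

The problem of covering the integers economically by translates of a finite set goes back to Newman~\cite{Newman}. It was taken up for $\bbZ^d$ by Schmidt and Tuller~\cite{ST1,ST2}, and for general groups by Bollob\'as, Janson and Riordan~\cite{BJR}. Much of this work is concerned with estimating the density of the best covering. Our concern here is what kind of number this density can be.

Let $S$ be a finite, non-empty subset of $\bbZ^d$. Call a set or function on $\bbZ^d$ \emph{periodic} if it is invariant under a subgroup of finite index. The \emph{covering density} $\tau(S)$ is the infimum of the densities of periodic sets $T$ with $T+S=\bbZ^d$; allowing non-periodic $T$ gives the same value (see \cite[Section~11]{BJR}). The \emph{covering multiplicity} is
\[
 \kappa(S):=|S|\,\tau(S)\ge1,
\]
and $1/\kappa(S)$ is the \emph{efficiency} of $S$. By compactness, $\kappa(S)=1$ if and only if $S$ tiles $\bbZ^d$. We write $\cK_d$ for the set of all values of $\kappa(S)$ with $S\subset\bbZ^d$. Passing from $S$ to $S\times\{0\}$ shows that $\cK_d\subseteq\cK_{d+1}$.

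For $d=1$ some optimal covering is periodic, so $\kappa(S)$ is rational and can be found exactly~\cite{ST1,BJR}. Whether any of this survives for $d\ge2$ is raised in \cite{ST2} and \cite[Section~11]{BJR}, and again by Frankl, Kupavskii and Sagdeev~\cite{FKS}. The progress so far concerns tilings. Bhattacharya~\cite{Bh} proved that every tile of $\bbZ^2$ tiles periodically, so that `$\kappa(S)=1$' is decidable in the plane. Tiles with no periodic tiling were found by Greenfeld and Tao~\cite{GT} in high dimension and by OpenAI~\cite{OpenAI} in $\bbZ^3$, and Demaine and Langerman~\cite{DL} showed that tiling is undecidable in $\bbZ^3$. These results leave open the planar questions for coverings, and the rationality question in every dimension $d\ge2$.

Our main result, Theorem~\ref{Tmain}, is that
\[
 \bigcup_{d\ge1}\cK_d=\{x\ge1: x\text{ is NP-approximable from above}\}.
\]
The condition means that upper bounds for $x$ with error at most $1/n$ have certificates that can be checked in time polynomial in $n$. For example, some finite set has covering multiplicity exactly $\pi$. In low dimensions we prove the following.
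\begin{itemize}
\item $\cK_2$ contains every real algebraic number $x\ge1$ (Theorem~\ref{Talg}). In particular, some finite subset of $\bbZ^2$ has no optimal periodic covering.
\item For each rational $x>1$, it is undecidable whether a given $S\subset\bbZ^2$ has $\kappa(S)\le x$ (Theorem~\ref{Tundec}). Thus $x=1$ is the only decidable rational threshold in $[1,\infty)$.
\item There are sets $S\subseteq\{0,\dots,s\}$ of bounded size all of whose optimal periodic coverings have period at least $2^{cs}$ (Theorem~\ref{Tperiod}). This settles \cite[Question~5.3]{BJR}, where the bound $2^{o(s)}$ was expected.
\end{itemize}

In Section~\ref{Senergy} we show that covering multiplicities are the same as ground state energies of lattice models. We then treat $\bbZ$, $\bbZ^2$ and $\bbZ^d$ in Sections~\ref{SZ}, \ref{SZ2} and~\ref{SZd}. The difficulty in the last two is that a covering problem cannot enforce any rule absolutely: a violation can always be paid for with a few more translates. We must therefore find rules for which the gain from cheating is at most \emph{linear} in the number of violations. One lemma, on probabilistically checkable proofs, is proved in the appendix. Earlier work related to each argument is discussed where the argument appears.

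\section{Coverings vs.\ energies}\label{Senergy}

A \emph{local cost} on $\bbZ^d$ is a function $h:\Sigma^W\to\bbQ$, where $\Sigma$ is a finite alphabet and $W\subset\bbZ^d$ is finite and non-empty. Given a \emph{configuration} $\sigma:\bbZ^d\to\Sigma$ and a site $g\in\bbZ^d$, put $\sigma[g]:=(\sigma(g+w))_{w\in W}$ and $h_g(\sigma):=h(\sigma[g])$. Writing $\mean{\cdot}$ for the mean of a periodic function, the \emph{energy} of $h$ is
\[
 E(h):=\inf\{\mean{h_g(\sigma)}:\sigma\text{ periodic}\}.
\]
We use interval notation for sets of integers when no confusion can arise. Let $E_r$ be the minimum over $\sigma$ of $\sum_{g\in[0,r)^d}h_g(\sigma)$. Then
\begin{equation}\label{Er}
 E_r\le r^dE(h)\le E_r+O(r^{d-1}).
\end{equation}
The first inequality follows by averaging, and the second by repeating a best pattern on $[0,r)^d$ periodically.

We shall often specify finitely many local rules, and call a site a \emph{defect} if one of the rules fails there. By \eqref{Er} and compactness, the cost $\one_{\text{defect}}$ has energy $0$ if some configuration has no defects, and positive energy otherwise.

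\begin{theorem}\label{Tenergy}
For every $d\ge1$, a real number $x$ lies in $\cK_d$ if and only if $x\ge1$ and $x=E(h)$ for some local cost $h$ on $\bbZ^d$.
\end{theorem}

The main step is the case where $h$ does not vary much.

\begin{lemma}\label{Lencode}
Let $H\ge1$ and $b\ge4H+2$ be integers, and let $q>1/b$ be rational. Suppose that $h:\Sigma^W\to\bbZ$ is a local cost on $\bbZ^d$ with $b+H\le h\le b+2H$. Then one can compute a finite set $S\subset\bbZ^d$ with $\kappa(S)=qE(h)$. Moreover, $|S|\le C$ and $\diam S\le C(1+\diam W)$, where $C$ depends only on $|\Sigma|$, $|W|$, $b$ and $q$.
\end{lemma}

The set $S$ will be built by interleaving many smaller sets in a random order. The next lemma records what we need from the randomness.

\begin{lemma}\label{Lrandom}
Let $\cA$ be a finite family of finite sets, let $\alpha$ be a rational strictly between the smallest and largest size of a member of $\cA$, and let $K\ge1$ be an integer. There are an integer $N$ and sets $A_r\in\cA$, $r\in\bbZ_N$, with $\sum_r|A_r|=\alpha N$ and the following property. Given $J\subseteq[0,N)$ with $|J|\le K$, and $Y_u^+,Y_u^-\in\cA$ for each $u\in J$, there is $y\in[0,N)$ such that, for every $u\in J$,
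\[
 A_{y-u}=Y_u^+\ \text{ if }y\ge u,\qquad A_{y-u}=Y_u^-\ \text{ if }y<u.
\]
\end{lemma}

\begin{proof}
Take a distribution on $\cA$ with mean size $\alpha$, all of whose probabilities are rational and at least $p>0$. Let $N$ be a large multiple of their denominators, and choose the $A_r$ independently from this distribution. With probability at least $(N+1)^{-|\cA|}$ each member of $\cA$ occurs exactly the expected number of times, since this is the most likely vector of frequencies; in that case $\sum|A_r|=\alpha N$.

For given $J$ there are at least $N/K^2$ values of $y$ for which the sets $y-J\subseteq\bbZ_N$ are disjoint. Hence the required property fails with probability at most $(1+N|\cA|^2)^K(1-p^K)^{N/K^2}$, which is exponentially small in $N$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{Lencode}]
Throughout the proof we identify an integer $t$ with the vector $(t,0,\dots,0)$. Adding a point to $W$ if necessary, assume that $1\in W-W$. Put $V:=W-W+[-\lceil q\rceil,\lceil q\rceil]$ and $V':=V+\{-1,0\}$.

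\smallskip\emph{Encoding configurations.}
Let $M$ be a large integer, $P:=bM$, and $B:=\{iM+i^2:0\le i<b\}$. Consecutive elements of $B+P\bbZ$ differ by at most $M+2b$, and $M+2b<qP$. Also,
\begin{equation}\label{sidon}
 |B\cap(B+t)|\le2\quad\text{in $\bbZ_P$, for all }t\not\equiv0.
\end{equation}
Indeed, the residue of $(i-j)M+i^2-j^2$ determines $i^2-j^2$ and leaves at most two possibilities for $i-j$. For the patterns $p\in\Sigma^W$ choose disjoint sets $X_p\subset[0,P)\setminus B$ with $|X_p|=h(p)-b$, so that $H\le|X_p|\le2H$. Let $\pi$ be the map multiplying the first coordinate by $P$, and for $F\subseteq\bbZ^d$ let
\[
 U(\sigma,F):=\bigcup_{g\in F}\bigl(\pi g+(B\cup X_{\sigma[g]})\bigr).
\]
The site $g$ contributes exactly $h_g(\sigma)$ points to this set.

Let $\Omega:=\pi V+(-P,P)$, and let $\cA$ consist of the subsets of $\Omega$ that meet $U(\sigma,V)-t$ for every $\sigma$ and every $t\in[0,P)$. Then:
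\begin{enumerate}
\item[(a)] $U(\sigma,\bbZ^d)$ meets $z+A$ for all $\sigma$, all $z\in\bbZ^d$ and all $A\in\cA$;
\item[(b)] if a set $U$ meets $z+A$ for all $A\in\cA$, then $U\supseteq z-t+U(\sigma,V)$ for some $\sigma$ and some $t\in[0,P)$.
\end{enumerate}
For (a), write $z=\pi g+t$. For (b), note that $\Omega\setminus(U-z)\notin\cA$.

\smallskip\emph{The set $S$.}
The family $\cA$ contains the interval $(-M-2b,0]$, of size less than $qP$, and $\Omega$, of size more than $qP$. Apply Lemma~\ref{Lrandom} with $\alpha=qP$ and $K=|V'|(|V'|+1)(2b-2)$. Let $\nu$ multiply the first coordinate by $N$, and set
\[
 S:=\bigcup_{r=0}^{N-1}(r-\nu A_r).
\]
Then $|S|=qNP$. The $A_r$ can be found by exhaustive search. Since $P$, $|\Omega|$ and $K$ are bounded in terms of $|\Sigma|,|W|,b,q$, so is $N$, and the bounds on $|S|$ and $\diam S$ follow.

By (a), $\nu U(\sigma,\bbZ^d)+S=\bbZ^d$ for every $\sigma$, so $\tau(S)\le E(h)/(NP)$. It remains to show that every periodic $T$ with $T+S=\bbZ^d$ has density at least $E(h)/(NP)$. Fix such a $T$; all choices below are to be made periodically.

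\smallskip\emph{The structure of $T$.}
Partition $\bbZ^d$ into the \emph{cells} $C_g:=\nu\pi g+[0,NP)$, and let $m(g):=|T\cap C_g|$. Our aim is to prove that $\mean m\ge E(h)$. Call $g$ \emph{heavy} if $m(g)\ge2b-2$, and \emph{crowded} if $\sum_{g'\in g+V'}m(g')>K$. Call $g$ \emph{bad} if it is heavy or crowded, and \emph{good} otherwise. If $g$ is crowded, then some $g'\in g+V'$ has $m(g')\ge(|V'|+1)(2b-2)$. Such a $g'$ is itself bad, and arises from at most $|V'|$ sites $g$. So, if there are bad sites,
\begin{equation}\label{bad}
 \text{the average of $m$ over the bad sites is at least $2b-2$.}
\end{equation}

Let $g$ be good. The elements of $T$ whose translates meet $\nu\pi g+[0,N)$ lie in the cells $C_{g'}$, $g'\in g+V'$. Hence their first coordinates occupy a set $J\subseteq[0,N)$ of at most $K$ residues modulo $N$. For $u\in J$ let $U_u:=\{z:\nu z+u\in T\}$. For $y\in[0,N)$, the point $\nu\pi g+y$ is covered by an element with residue $u$ if and only if $U_u$ meets
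\[
 \pi g+A_{y-u}\quad(\text{if }y\ge u),\qquad \pi g-1+A_{y-u}\quad(\text{if }y<u).
\]
If each $U_u$ missed some set $\pi g+Y_u^+$ and some set $\pi g-1+Y_u^-$ with $Y_u^\pm\in\cA$, then Lemma~\ref{Lrandom} would give an uncovered point. So (b) applies to some $U_u$, with $z=\pi g$ or $z=\pi g-1$. It follows that $T$ contains a set $\gamma+\nu U(\sigma,g+V)$ with $-NP\le\gamma<N$. If $\gamma<0$, add $NP$ to $\gamma$ and shift $\sigma$ by one site. In either case we obtain an \emph{offset} $\gamma(g)\in[0,NP)$ and a configuration $\sigma^g$ with
\begin{equation}\label{local}
 T\supseteq\gamma(g)+\nu U\bigl(\sigma^g,\;g+W-W+\{-1,0\}\bigr).
\end{equation}
In particular, for $g'\in g+W-W$, the set $T$ contains all $b$ points of $C_{g'}$ whose first coordinate lies in $\gamma(g)+NB$ modulo $NP$. Call points in these residue classes \emph{anchors} for the offset $\gamma(g)$. By \eqref{sidon}, a cell containing the anchors for two different offsets is heavy. Therefore
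\begin{equation}\label{same}
 \gamma(g)=\gamma(g')\quad\text{whenever $g,g'$ are good and }g'-g\in W-W.
\end{equation}

If $g$ is good, then the \emph{shifted cell} $C_g+\gamma(g)$ contains a subset of $T$ of the form $\gamma(g)+\nu(\pi g+X_p)$ for at least one pattern $p$. Call $g$ \emph{regular} if this holds for exactly one pattern, $p_g$ say. If $g$ and $g'$ are regular and $g+W$ meets $g'+W$, then \eqref{local} and \eqref{same} give $p_g=\sigma^g[g]$ and $p_{g'}=\sigma^g[g']$. So these patterns agree where they overlap, and there is a periodic configuration $\sigma$ with $\sigma[g]=p_g$ for all regular $g$. For every good $g$, the shifted cell contains at least $h_g(\sigma)-b$ points of $T$ other than anchors: this is clear if $g$ is regular, and otherwise it contains at least $2H$ such points.

\smallskip\emph{Counting.}
Consider a maximal run $g+1,\dots,g+l$ of good sites. By \eqref{same} they have a common offset. The union of their cells contains $lb$ anchors, and also the shifted cells of the first $l-1$ sites. Thus
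\[
 \sum_{i=1}^l m(g+i)\ge\sum_{i=1}^l h_{g+i}(\sigma)-2H.
\]
Charge the loss $2H$ to the bad site $g+l+1$. In a row with no bad site there is no loss on average. Since $2b-2\ge\max h+2H$, \eqref{bad} shows that the bad sites can pay both these charges and their own values of $h_g(\sigma)$. Hence $\mean m\ge\mean{h_g(\sigma)}\ge E(h)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tenergy}]
Given $S$, identify sets $T$ with $0/1$ configurations and take
\[
 h_g(T):=|S|\bigl(\one_{g\in T}+\one_{g\notin T+S}\bigr).
\]
Each uncovered point can be covered by one further translate, so $E(h)=\kappa(S)$.

Conversely, $1=\kappa(\{0\})$, so let $x>1$ be an energy. Write $x=qE(h)$, with $q>0$ rational and $h$ integer-valued. Partition $\bbZ^d$ into cubical blocks of side $r$, and regard the content of a block as one letter. Summing $h$ over a block gives a local cost $h^{(r)}\ge E_r$ on the new alphabet, with energy $r^dE(h)$. Let $H:=Cr^{d-1}$, where $C=C(h)$ is a large integer, and let $h':=\min\{h^{(r)},E_r+H\}$.

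We claim that $E(h')=E(h^{(r)})$. Given a periodic configuration, replace the content of each block with $h^{(r)}>E_r+H$ by the restriction to $[0,r)^d$ of a configuration attaining $E_r$. Each such block now costs $E_r+O(r^{d-1})$, and its replacement changes the total cost of the unreplaced blocks by $O(r^{d-1})$. For large $C$, the mean of $h^{(r)}$ afterwards is thus at most the mean of $h'$ before. As $h'\le h^{(r)}$, the claim follows.

Put $b:=E_r-H$. By \eqref{Er}, $b\sim r^dE(h)$, so for large $r$ we have $b\ge4H+2$ and $qr^{-d}>1/b$. Lemma~\ref{Lencode}, applied to $h'$ and $qr^{-d}$, gives $S$ with $\kappa(S)=x$.
\end{proof}

\begin{remark}
Merging several conditions into one set by a random partition is a device used for tilings by Greenfeld and Tao~\cite{GT}. There it requires an extra torsion factor, and by~\cite{Bh} no version for tilings can give the results of Section~\ref{SZ2}. Lemma~\ref{Lrandom} is a translation-invariant relative of the set systems of Lund and Yannakakis~\cite{LY}. It expresses the inefficiency of random sets (compare \cite{Newman} and \cite[Theorem~4.1]{BJR}), which here makes every unintended covering expensive.
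\end{remark}

\section{$G=\bbZ$}\label{SZ}

Every element of $\cK_1$ is rational \cite{ST1,BJR}, so Theorem~\ref{Tenergy}, applied to constant costs, shows that $\cK_1=\bbQ\cap[1,\infty)$. The interesting quantity in one dimension is the least period $\ell(S)$ of an optimal covering. Let $\ell(s)$ be the maximum of $\ell(S)$ over $S\subseteq[0,s]$. Schmidt and Tuller~\cite{ST1} proved that $\ell(s)\le s(2^s+1)$. Bollob\'as, Janson and Riordan~\cite{BJR} improved this to $2^s$, and expected that $\ell(s)=2^{o(s)}$. For tiles far more is true: {\L}aba and Zakharov~\cite{LZ} showed that then $\ell(S)\le\exp(O(\log^2s/\log\log s))$. For coverings, the exponential bound turns out to be the right one.

\begin{theorem}\label{Tperiod}
There are constants $k$ and $c>0$ such that, for every large $s$, some $S\subseteq[0,s]$ with $|S|\le k$ has $\ell(S)\ge2^{cs}$. In particular, $\ell(s)=2^{\Theta(s)}$.
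\end{theorem}

\begin{proof}
Let $n\ge3$ be odd. Each $z\in\bbZ$ carries three bits $a_z,x_z,c_z$, and $z$ is a \emph{break} if $a_z=a_{z+1}$. The rules at $z$ are:
\begin{itemize}
\item $a_{z+n}=a_z$ and $x_{z+n}\equiv x_z+c_z\pmod2$;
\item if $z$ is not a break, then $c_{z+1}=x_zc_z$;
\item if $z$ is a break, then $x_zc_z=0$ and $c_{z+1}=1$.
\end{itemize}
Suppose that there are no defects. The set of breaks has period $n$, and is non-empty as $n$ is odd. Read the bits $x_z$ after one break, up to and including the next, as a binary number with its lowest digit first. The $c_z$ are carries, and the rules say that shifting by $n$ increases this number by $1$, without overflow. This cannot go on for ever. Hence $E(\one_{\text{defect}})>0$.

On the other hand, take one break in every $n$ sites, and let the counter run modulo $2^n$. This gives one defect in every $n2^n$ sites, so $E(\one_{\text{defect}})\le2^{-n}$.

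Apply Lemma~\ref{Lencode} to $h=7+\one_{\text{defect}}$, with $W=\{0,1,n\}$, $b=6$ and $H=q=1$. We obtain a set $S$ with $|S|=O(1)$, $\diam S=O(n)$ and $7<\kappa(S)\le7+2^{-n}$. Since $\ell(S)\kappa(S)$ is an integer, $\ell(S)\ge2^n$.
\end{proof}

\section{$G=\bbZ^2$}\label{SZ2}

We begin with the decision problem.

\begin{theorem}\label{Tundec}
Fix a rational $x>1$. No algorithm decides, given a finite $S\subset\bbZ^2$, whether $\kappa(S)\le x$.
\end{theorem}

\begin{proof}
Choose $b\ge6$ with $x>1+1/b$. Given a finite set of Wang tiles, use them as the alphabet, and call a site a defect if its tile does not match all its neighbours. Apply Lemma~\ref{Lencode} to $h=b+1+\one_{\text{defect}}$, with $H=1$ and $q=x/(b+1)$. Then $\kappa(S)=x$ if the Wang tiles tile the plane, and $\kappa(S)>x$ otherwise. By Berger's theorem~\cite{Berger}, it is undecidable which case holds.
\end{proof}

An aperiodic set of Wang tiles has energy $0$, so this argument gives no information about rationality. Nor is it enough to take tiles that force an irrational frequency, since a sparse periodic array of defects might then save more than it costs. We shall show that for suitable rules this does not happen.

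\begin{theorem}\label{Talg}
For every real algebraic number $x\ge1$ there is a finite $S\subset\bbZ^2$ with $\kappa(S)=x$.
\end{theorem}

\begin{proof}
We may add constants to a cost. So, by Theorem~\ref{Tenergy}, it suffices to show that each irrational algebraic number $0<\theta<1$ is an energy on $\bbZ^2$. Let $f(t)=\sum_{j=0}^na_jt^j\in\bbZ[t]$ be its minimal polynomial, so $f'(\theta)\ne0$. Choose an integer $R$ such that $f$ has no other root within $3/R$ of $\theta$.

Each site carries bits $u_1,\dots,u_n,v$ and integers $\alpha_j,\beta_j\in[-M,M]$, $0\le j\le n$, where $M$ is a large constant. Put $u_0:=1$,
\[
 F_j:=u_jv-u_{j+1}\quad(0\le j<n),\qquad F_n:=\sum_{j=0}^na_ju_j,
\]
and write $\partial_i\phi(z):=\phi(z+\ee_i)-\phi(z)$, where $\ee_i$ is the $i$th unit vector. The rules at $z$ are:
\begin{enumerate}
\item[(A1)] $\partial_2u_j=0$ for all $j$, and $\partial_1v=0$;
\item[(A2)] $F_j=\partial_1\alpha_j+\partial_2\beta_j$ for all $j$;
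\item[(A3)] $\bigl|\sum_{t=0}^{R-1}v(z+t\ee_2)-R\theta\bigr|<1$.
\end{enumerate}
We shall show that some configuration has no defects and has $v=1$ with frequency $\theta$, and that every periodic configuration with defect density $\rho$ satisfies
\begin{equation}\label{stable}
 \mean v=\theta+O(\rho).
\end{equation}
Here and below, implicit constants depend only on the rules. Together with \eqref{Er}, these two facts give $E(v+\lambda\one_{\text{defect}})=\theta$ for large integers $\lambda$.

\smallskip\emph{A configuration with no defects.}
Let $\phi_j(z)$ and $\psi(z)$ be the fractional parts of $z_1\theta^j$ and $z_2\theta$, and put $u_j:=\theta^j-\partial_1\phi_j$ and $v:=\theta-\partial_2\psi$. These are bits, and they satisfy (A1) and (A3). Moreover,
\[
 F_j=\partial_1(\phi_{j+1}-v\phi_j)-\partial_2(\theta^j\psi)\quad(j<n),\qquad F_n=-\partial_1\sum_ja_j\phi_j.
\]
So each $F_j$ is an integer-valued function that is the divergence of a bounded real flow on the edges of $\bbZ^2$. By the integrality theorem for network flows and compactness, the flow on each edge can be rounded up or down without changing the divergence. This gives (A2), provided $M$ is large.

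\smallskip\emph{Clean squares.}
Now take any configuration, and call a set of sites \emph{clean} if it contains no defect. In a clean rectangle, $u_j$ depends only on the column and $v$ only on the row. Let $\bar u_j$ and $\bar v$ be the averages over a clean square of side $r$. Summing (A2) over the square gives $\bar u_{j+1}=\bar u_j\bar v+O(1/r)$ and $\sum a_j\bar u_j=O(1/r)$. Hence $\bar u_j=\bar v^j+O(1/r)$ and $f(\bar v)=O(1/r)$. By (A3), $|\bar v-\theta|\le1/R+O(1/r)$. As $\theta$ is a simple root, it follows that $\bar v=\theta+O(1/r)$ and $\bar u_j=\theta^j+O(1/r)$.

A horizontal or vertical segment in a clean square is a full row or column of a clean square. Consequently:
\begin{enumerate}
\item[$(*)$] inside a clean square, the sum of $u_j-\theta^j$ over any horizontal segment is $O(1)$, and so is the sum of $v-\theta$ over any vertical segment.
\end{enumerate}
Let $D_j:=(u_j-\theta^j)(v-\theta)$. The sum of $D_j$ over a clean rectangle is a row sum of $u_j-\theta^j$ times a column sum of $v-\theta$. So its sum over a clean square, of any size, is $O(1)$.

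\smallskip\emph{Clean frames.}
A \emph{dyadic square} is a set $2^lz+[0,2^l)^2$ with $l\ge0$, and a \emph{frame} is a set $Q\setminus Q'$ where $Q'\subsetneq Q$ are dyadic squares. We claim that the sum of $D_j$ over a clean frame is also $O(1)$.

Let $Q'=I'\times J'$. Cut the frame into at most $15$ rectangles along the two midlines of $Q$ and the lines through the sides of $Q'$. Let $I\times J$ be one of them. If $I=I'$, then $|J|$ is a multiple of $|I|$, so the rectangle contains a clean square of width $|I|$. Otherwise $I$ is disjoint from $I'$. In that case the vertical strip of $Q$ over $I$ is clean, so all its rows have the same sum. The strip passes through two quadrants of $Q$, and at least one of them is clean. In both cases $(*)$ shows that the row sum of $u_j-\theta^j$ in $I\times J$ is $O(1)$. Column sums are treated in the same way, which proves the claim.

\smallskip\emph{Proof of \eqref{stable}.}
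A dyadic square $Q$ with $m\ge1$ defects can be partitioned into at most $5m-3$ single sites, clean squares and clean frames; this is the familiar compressed quadtree. Indeed, let $Q'$ be the smallest dyadic square containing these defects. If $m=1$, two pieces suffice. Otherwise some number $i\ge2$ of the quadrants of $Q'$ contain defects, and by induction we need at most $1+(4-i)+5m-3i\le5m-3$ pieces.

Thus the sum of $D_j$ over $Q$ is $O(m+1)$. For a periodic configuration we get $\mean{D_j}=O(\rho)$, while (A2) gives $\mean{F_j}=O(\rho)$. Put $\delta:=\mean v-\theta$ and $\delta_j:=\mean{u_j}-\theta^j$. Then $\delta_0=0$ and, for $j<n$,
\[
 \delta_{j+1}=\theta\delta_j+\theta^j\delta+\mean{D_j}-\mean{F_j}=\theta\delta_j+\theta^j\delta+O(\rho).
\]
Hence $\delta_j=j\theta^{j-1}\delta+O(\rho)$, and so $f'(\theta)\delta=\mean{F_n}+O(\rho)=O(\rho)$. This proves \eqref{stable}.
\end{proof}

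Periodic sets have rational density, so taking $x=\sqrt2$ gives the following.

\begin{corollary}
There is a finite $S\subset\bbZ^2$ such that no periodic covering by translates of $S$ is optimal.\qed
\end{corollary}

\begin{remark}
Doing arithmetic on Sturmian sequences with bounded carries is an idea of Kari~\cite{Kari}. Bounds linear in the number of defects were proved for Robinson's hierarchical tilings by Mi\c{e}kisz~\cite{Miekisz} and by Watson and Cubitt~\cite{WC}. For general lattice models in the plane, the undecidability of the energy is due to Wang and Navascu\'es~\cite{WN}, and irrational energies are implicit in the hardness results of~\cite{WC}.
\end{remark}

\section{$G=\bbZ^d$}\label{SZd}

Say that a real number $x$ is \emph{NP-approximable from above} if there is a nondeterministic Turing machine which, given a positive integer $n$,
\begin{itemize}
\item halts on every branch in time polynomial in $n$ (not in $\log n$);
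\item outputs on every branch a rational number that is at least $x$;
\item outputs on some branch a number that is at most $x+1/n$.
\end{itemize}
In particular, this holds if the first $m$ digits of $x$ can be computed in time $2^{O(m)}$.

\begin{theorem}\label{Tmain}
A real number $x$ equals $\kappa(S)$ for some $d$ and some finite $S\subset\bbZ^d$ if and only if $x\ge1$ and $x$ is NP-approximable from above.
\end{theorem}

Necessity is easy. If $x=E(h)$, guess a pattern on a cube of side $Cn$ and output the mean cost of its periodic extension. This is at least $x$ and, by the argument for \eqref{Er}, some guess gives at most $x+1/n$. (Compare the upper bound in \cite{WC}.) The rest of the section is devoted to sufficiency.

\begin{remark}
The statement is modelled on the theorem of Hochman and Meyerovitch~\cite{HM} that the entropies of multidimensional shifts of finite type are the non-negative reals computable from above. There the rules are absolute, and no time bound appears. For energies, Watson and Cubitt~\cite{WC} and Aharonov and Irani~\cite{AI} encode hard computations in the digits of one number, but do not characterize the numbers that occur.

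In their constructions a single defect can spoil a computation, so only a bounded amount of energy can depend on it. That is not enough here. A computation of size $n^C$ has to control the energy per site to precision $1/n$, so it must withstand a great many defects. We achieve this by laying out a probabilistically checkable proof in the lattice. The use of parallel hyperplanes for computations of different sizes follows Hochman~\cite{Hochman}.
\end{remark}

It is convenient to describe computations by formulas. Regard a word of length $M$ over the alphabet $\{0,1\}^g$ as $g$ unary \emph{letter relations} on $[0,M)$. This set also carries the \emph{built-in} relations $\Eq$ (equality), $\Succ$ (successor), $\First$ and $\Last$. A \emph{formula} $\varphi(x_1,\dots,x_D)$ is a Boolean combination of atoms $R(x_{i_1},\dots,x_{i_k})$ with $i_1,\dots,i_k$ distinct. Here $R$ is a letter relation, a built-in relation, or one of finitely many \emph{auxiliary} relations.

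\begin{lemma}\label{Lpcp}
There is an absolute integer constant $c\ge1$ such that, for every $g$ and every language $\cL\in\mathrm{NP}$ over $\{0,1\}^g$, there is a formula $\varphi$ with the following properties. Let $w$ be a word of length $M=2^n\ge2$, and let $w'$ be its prefix of length $2^{\lceil n/2\rceil}$.
\begin{enumerate}
\item[(i)] If $w'\in\cL$, then the auxiliary relations on $[0,M)$ can be chosen so that $\varphi$ holds for all tuples.
\item[(ii)] If $w'\notin\cL$ and $M\ge M_0(\cL)$, then for every choice of the auxiliary relations, $\varphi$ fails for a proportion at least $M^{-c}$ of all tuples.
\end{enumerate}
\end{lemma}

The proof is in the appendix. The point is that $c$ does not depend on $\cL$, although the number of variables does.

\subsection*{The rules}
By Theorem~\ref{Tenergy}, after subtracting an integer from $x$, it suffices to show that each real $0\le y<1$ that is NP-approximable from above is an energy. Put
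\[
 \gamma:=c+3,\qquad g:=2\gamma+2.
\]
A \emph{digit} is an element of $[0,2^g)$, identified with $\{0,1\}^g$. Write $\val(\xi_0,\dots,\xi_{L-1}):=\sum_l\xi_l2^{-g(l+1)}$, and let $y_0,y_1,\dots$ be the digits of $y$ in base $2^g$. Let $\cL$ consist of the words $w$ of length $2^L$, $L\ge1$, such that on input $2^{gL}$ some branch of the machine for $y$ outputs a number at most
\[
 \val\bigl(w(1),w(2),w(4),\dots,w(2^{L-1})\bigr)+2^{1-gL}.
\]
Then $\cL\in\mathrm{NP}$. If $w(2^l)=y_l$ for all $l<L$, then $w\in\cL$. In the other direction,
\begin{equation}\label{accept}
 w\in\cL\quad\Longrightarrow\quad\val\bigl(w(1),w(2),\dots,w(2^{L-1})\bigr)\ge y-2^{1-gL}.
\end{equation}

Let $\varphi(x_1,\dots,x_D)$ be given by Lemma~\ref{Lpcp}. Adding unused variables, assume that $D$ exceeds $g$ and the arity of every relation. We work in dimension $d:=D+1$, with axes numbered $0,\dots,D$. The letter at a site will be a list of \emph{fields}, each with a \emph{support}, which is a set of axes. The fields are:
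\begin{itemize}
\item for each axis $i$, a bit $a_i$ and a digit $b_i$, with support $\{i\}$;
\item for distinct axes $i,j$, an integer $s_{ij}\in[-2,2]$ and a bit $p_{ij}$, with support $\{i,j\}$;
\item for each $k$-ary relation $R$ (of any of the three kinds) and each tuple $\bi=(i_1,\dots,i_k)$ of distinct non-zero axes, a bit $R_\bi$ with support $\{0,i_1,\dots,i_k\}$.
\end{itemize}
Each assertion in the following list, for each choice of indices, is a separate rule at the site $z$.
\begin{enumerate}
\item[(R0)] If $i$ is not in the support of a field, then that field has the same value at $z$ and $z+\ee_i$.
\item[(R1)] We have $a_i(z+\ee_i)\ne a_i(z)$. To any three axes one can assign integers $v_i\ge0$ so that, for $i,j$ among them, $a_i=\one_{v_i=0}$ and $s_{ij}$ is $v_i-v_j$ truncated to $[-2,2]$. If $s_{ij}=0$ then $b_i=b_j$.
\item[(R2)] If $s_{ij}\ge1$ then $p_{ij}=s_{ij}-1$. We have $p_{ij}(z+\ee_i)\ne p_{ij}(z)$ if and only if $s_{ij}(z)\ge1$.
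\item[(R3)] $\First_i$ holds if and only if $s_{i0}\ge1$. We have $\Last_i(z)=\First_i(z+\ee_i)$. If $\First_i$ or $\First_j$ holds, then $\Eq_{ij}$ holds if and only if both do. If neither holds, then $\Eq_{ij}(z)=\Eq_{ij}(z-\ee_i-\ee_j)$. $\Succ_{ij}(z)$ holds if and only if $\Last_i(z)$ fails and $\Eq_{ij}(z+\ee_i)$ holds. Unless $\First_1$ holds, the $g$ letter fields with index $1$ spell $b_1$.
\item[(R4)] If $\bi'$ is obtained from $\bi$ by replacing an entry $i$ by a new axis $j\ne0$, and $\Eq_{ij}$ holds, then $R_\bi=R_{\bi'}$.
\item[(R5)] $\varphi$ holds when each atom $R(x_{i_1},\dots,x_{i_k})$ is given the value $R_\bi$.
\end{enumerate}
Note that each rule in (R1)--(R3) involves at most three axes, counting both supports and shifts. Finally, the \emph{payment} at $z$ is
\[
 \omega(z):=\begin{cases}b_1&\text{if $s_{1i}=0$ for all $2\le i\le g$},\\0&\text{otherwise.}\end{cases}
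\]
We shall show that $h:=\omega+\lambda\one_{\text{defect}}$ has energy $y$ when $\lambda$ is a large integer.

Here is a configuration with no defects. Let $v_i$ be the exponent of $2$ in $3z_i+1$, so that $v_i\ge l$ on one residue class modulo $2^l$. Define $a_i$ and $s_{ij}$ as in (R1), and put $b_i:=y_{v_i}$. Along the $i$th axis the positive values of $s_{ij}$ alternate between $1$ and $2$, so (R2) can be satisfied. In a hyperplane $z_0=\text{const}$, the positions with $v_i>v_0$ cut each other axis into blocks of length $M=2^{v_0+1}$. Let $x_i\in[0,M)$ be the place of $z_i$ in its block. If $x_i\ne0$, then $v_i$ is the exponent of $2$ in $x_i$. So all blocks carry the same word $w$ of digits, once we set $w(0):=0$, and $w(2^l)=y_l$. Choose the auxiliary relations by Lemma~\ref{Lpcp}(i), and put $R_\bi(z):=R(x_{i_1},\dots,x_{i_k})$. All the rules now hold.

The sites with $v_1=\dots=v_g=l$ have density $2^{-g(l+1)}$, so the average of $\omega$ over large cubes tends to $y$. By \eqref{Er}, $E(h)\le y$.

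\subsection*{The lower bound}
Fix an arbitrary configuration. Let $Q$ be a dyadic cube of side $r=2^n$, and let $\df(Q)$ be the number of defects in it. If $r\ge2$, the \emph{children} of $Q$ are its $2^d$ dyadic subcubes of side $r/2$. Call $Q$ \emph{sparse} if $\df(Q)<\eta r^{-\gamma}|Q|$, and put
\[
 \beta(Q):=Cr^{-\gamma-1}|Q|.
\]
Here $0<\eta<1$ is a small constant and $C$ is a large one. These, and all implicit constants below, depend only on the rules.

\begin{lemma}\label{Lsparse}
To each sparse cube $Q$ one can assign a function $\omega_Q$ on $Q$ so that the following hold, where $X_Q(A):=\sum_{z\in A}(\omega_Q(z)-y)$.
\begin{enumerate}
\item[(i)] If $Q$ is a single site then $\omega_Q=\omega$. If $Q'$ is a sparse child of $Q$, then $\omega_Q=\omega_{Q'}$ on $Q'$.
\item[(ii)] Any two children $Q',Q''$ of $Q$ satisfy $|X_Q(Q')-X_Q(Q'')|\le\beta(Q')/2$.
\item[(iii)] $X_Q(Q)\ge-\beta(Q)$.
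\end{enumerate}
\end{lemma}

\begin{proof}
In this proof the implicit constants do not depend on $\eta$ or $C$. Let $\rho:=\df(Q)/|Q|<\eta r^{-\gamma}$.

\smallskip\emph{Cleaning.}
Consider one field. Choose $z,z'\in Q$ independently and uniformly, and change the coordinates of $z$ outside the support to those of $z'$, one at a time. Each step runs along a uniformly distributed line of $Q$ in the relevant direction, which contains a defect with probability at most $r\rho$. By (R0), the field changes with probability at most $dr\rho$. Fixing a suitable $z'$, we obtain a function that depends only on the coordinates in the support, and differs from the field on a proportion at most $dr\rho$ of $Q$.

Doing this for every field gives the \emph{cleaned} configuration on $Q$. Let $\omega_Q$ be its payment. We test a rule on the cleaned configuration only where all the sites it mentions lie in $Q$; then each rule fails at $O(r\rho|Q|)$ sites. A single failure of a rule in (R1)--(R3) would be repeated at $r^{-3}|Q|$ or more sites. Since $\gamma\ge4$ and $\eta$ is small, these rules hold throughout $Q$.

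Similarly, if $Q'$ is a sparse child, then the cleaned configurations of $Q$ and $Q'$ differ on a proportion $O(\eta r^{1-\gamma})$ of $Q'$. The fields $b_1$ and $s_{1i}$ depend on at most two coordinates, so they agree exactly. This proves (i). From now on we work in the cleaned configuration of $Q$.

\smallskip\emph{Levels.}
Let $Z_i^0$ be the projection of $Q$ to the $i$th axis. We construct sets $Z_i^0\supset Z_i^1\supset\dots\supset Z_i^n$, where $Z_i^l$ is the intersection of $Z_i^0$ with a residue class modulo $2^l$, and say that the positions in $Z_i^l\setminus Z_i^{l+1}$ have \emph{level} $l$. For $l<n$ and $i\ne j$ they will satisfy:
\begin{enumerate}
\item[$(*_l)$] if $z_j$ has level $l$ and $z_i\in Z_i^l$, then $s_{ij}\ge0$, with equality if and only if $z_i$ has level $l$.
\end{enumerate}
Let $Z_i^1$ be the set where $a_i=0$; then $(*_0)$ follows from (R1). Suppose that $(*_0),\dots,(*_l)$ hold and $l+1<n$, and let $z_j$ have level $l$. Then $s_{ij}\ge1$ exactly when $z_i\in Z_i^{l+1}$. By (R2), the values of $s_{ij}$ along $Z_i^{l+1}$ alternate between $1$ and $2$. They do not depend on $j$ or $z_j$: if $z_k$ has level $l$ on a third axis, then $s_{jk}=0$, so $s_{ij}=s_{ik}$ by (R1). Let $Z_i^{l+2}$ be the set where the value is $2$. Comparing two positions with a position of level $l$ on a third axis, we get $(*_{l+1})$ from (R1).

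By (R1), all positions of level $l<n$ carry the same digit, $\xi_l$ say. Thus $\omega_Q(z)=\xi_l$ if $z_1,\dots,z_g$ all have level $l<n$. At any other site $\omega_Q(z)=0$, unless $z_i\in Z_i^n$ for all $1\le i\le g$. Along each side of a child, a level $l\le n-2$ occupies a proportion exactly $2^{-l-1}$, and just one position is left over. Hence the average of $\omega_Q$ on any child lies between
\begin{equation}\label{child}
 \val(\xi_0,\dots,\xi_{n-2})\quad\text{and}\quad\val(\xi_0,\dots,\xi_{n-2})+2^g(r/2)^{-g}.
\end{equation}
This gives (ii), provided $C\ge2^{g+1}$.

\smallskip\emph{Reading the proof.}
As $C$ is large and $X_Q(Q)\ge-|Q|$, in proving (iii) we may assume that $r$ is large. Fix $z_0$ of level $n-2$. On each axis $i\ge1$, the field $\First_i$ then holds at exactly two positions, $t_i$ and $t_i+M$, where $M:=r/2$. Identify the box $\{z_0\}\times\prod_i[t_i,t_i+M)$ with $[0,M)^D$. Each field $R_\bi$ defines a relation on $[0,M)$. By (R3), the built-in relations have their intended meanings, and the letter fields with index $1$ spell a word $w$ with $w(2^l)=\xi_l$ for $l\le n-2$.

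The box has $|Q|/(2^Dr)$ sites, so (R4) and (R5) fail on a proportion $O(r^2\rho)$ of it. Let $\bi,\bi'$ be as in (R4). Each $k$-tuple on which the relations $R_\bi$ and $R_{\bi'}$ differ causes $M^{D-k-1}$ failures. So they differ on a proportion $O(r^3\rho)$ of all $k$-tuples. Since $k<D$, such replacements connect every $\bi$ to $(1,\dots,k)$. Interpret each $R$ as $R_{(1,\dots,k)}$. By (R5), $\varphi$ then fails for a proportion $O(r^3\rho)=O(\eta r^{-c})$ of all tuples, which is less than $M^{-c}$.

By Lemma~\ref{Lpcp}(ii), the prefix of $w$ of length $2^L$, $L:=\lceil(n-1)/2\rceil$, lies in $\cL$. So \eqref{accept} gives
\[
 \val(\xi_0,\dots,\xi_{n-2})\ge y-2^{1-gL}\ge y-2(r/2)^{-\gamma-1},
\]
and (iii) follows from \eqref{child}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tmain}]
It remains to show that $E(h)\ge y$. For a dyadic cube $Q$ define
\[
 \Psi(Q):=\begin{cases}\min\{X_Q(Q),\beta(Q)\}&\text{if $Q$ is sparse},\\ \beta(Q)&\text{otherwise.}\end{cases}
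\]
By Lemma~\ref{Lsparse}(iii), $|\Psi(Q)|\le\beta(Q)$. We claim that if $Q$ has side $r\ge2$, then
\begin{equation}\label{step}
 \Psi(Q)\le\sum_{Q'}\Psi(Q')+O\bigl(\df(Q)/r\bigr),
\end{equation}
where the sum is over the children of $Q$. If $Q$ is not sparse this is immediate, since every value of $\Psi$ involved is $O(r^{-\gamma-1}|Q|)=O(\df(Q)/r)$.

Suppose that $Q$ is sparse, and write $\beta'$ for the common value of $\beta(Q')$. By Lemma~\ref{Lsparse}(i), each child, sparse or not, has $\Psi(Q')\ge\min\{X_Q(Q'),\beta'\}$. If $X_Q(Q')\le\beta'$ for all children, then $\sum\Psi(Q')\ge X_Q(Q)\ge\Psi(Q)$. If not, then Lemma~\ref{Lsparse}(ii) gives $X_Q(Q')\ge\beta'/2$ for all children, so
\[
 \sum_{Q'}\Psi(Q')\ge2^{d-1}\beta'=2^\gamma\beta(Q)\ge\Psi(Q).
\]
This proves \eqref{step}.

For a single site $z$ we have $\Psi(\{z\})\le\omega(z)-y+(C+1)\df(\{z\})$. Iterate \eqref{step} down to single sites. Each defect contributes $O(\sum_l2^{-l})=O(1)$ to the error terms. So there is an integer $\lambda$, independent of the configuration, such that
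\[
 -\beta(Q)\le\Psi(Q)\le\sum_{z\in Q}(\omega(z)-y)+\lambda\df(Q)
\]
for every dyadic cube $Q$. Since $\beta(Q)/|Q|\to0$ as $r\to\infty$, \eqref{Er} gives $E(h)\ge y$.
\end{proof}

The dimension in this proof grows with the exponent in the running time, and we have not determined $\cK_d$ for any fixed $d\ge2$.

\begin{question}
Is $\cK_d\ne\cK_{d+1}$ for every $d\ge2$?
\end{question}

\appendix
\section{}

Here we prove Lemma~\ref{Lpcp}. The method is the arithmetization of Babai, Fortnow and Lund~\cite{BFL}, with the test for vanishing on a grid used by Ben-Sasson and Sudan~\cite{BS}; see Medina and Immerman~\cite{MI} for a related logical statement. We need only a weak soundness bound, but we need the verifier to be a single formula, so we give the details.

We use Fagin's theorem~\cite{Fagin} in the normal form due to Leivant~\cite{Leivant}; see also~\cite{EGG}.

\begin{theorem}[\cite{Fagin,Leivant}]\label{TFagin}
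Consider a property of a finite list of relations on $[0,M)$, $M\ge2$, that can be recognized in nondeterministic time polynomial in $M$. There is a formula in these relations, the built-in relations and some auxiliary relations, such that the property holds if and only if the auxiliary relations can be chosen to make the formula true for all tuples.
\end{theorem}

Our convention that the variables in an atom are distinct costs nothing. A repeated variable $x$ can be replaced by a new variable $x'$ under the hypothesis $\Eq(x,x')$. Constants for the first and last elements are removed in the same way, and we may assume that all arities are positive.

We also need a simple low-degree test. Let $F$ be a field with $p$ elements, and fix an integer $\Delta\ge1$. Call a polynomial \emph{low} if it has degree less than $\Delta$ in each variable. Given $f:F^j\to F$, call an axis-parallel line \emph{bad} if the restriction of $f$ to it is not given by a low polynomial. Let $\delta(f)$ be the sum, over the $j$ directions, of the proportion of lines that are bad.

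\begin{lemma}\label{Llow}
If $4j\Delta\le p$ and $\delta:=\delta(f)\le10^{-j}/\Delta$, then $f$ differs from some low polynomial on a proportion at most $\delta$ of $F^j$.
\end{lemma}

\begin{proof}
We use induction on $j$, the case $j=1$ being trivial. Call $t\in F$ \emph{typical} if $\delta(f(\cdot,t))\le4\delta$. At least $3p/4$ values are typical. For each of them, $f(\cdot,t)$ differs from a low polynomial $G_t$ on a proportion at most $4\delta$. Choose $\Delta$ typical values, and interpolate a low polynomial $G$ with $G(\cdot,t)=G_t$ for these values.

Let $t$ be any typical value. We have $G(x,t)=G_t(x)$ unless the line $\{x\}\times F$ is bad, or $f(x,t')\ne G_{t'}(x)$ for $t'=t$ or for one of the chosen values $t'$. This excludes a proportion at most $\delta+4\delta(\Delta+1)<1/2$ of all $x$. By the Schwartz--Zippel lemma, distinct low polynomials agree on a proportion at most $j\Delta/p\le1/4$. Hence $G(\cdot,t)=G_t$. So the set $A$ where $f\ne G$ has density $\mu\le1/4+4\delta\le1/2$.

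On a line that is not bad, $A$ is empty or misses at most $\Delta$ points. The variance of $\one_A$ on such a line is therefore at most $\Delta/p$ times its mean there. On a bad line it is at most $1/4$. The Efron--Stein inequality gives
\[
 \mu/2\le\mu(1-\mu)\le\delta/4+j\Delta\mu/p\le\delta/4+\mu/4,
\]
so $\mu\le\delta$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{Lpcp}]
Let $p$ be the largest prime not exceeding $M=2^n$, so that $p>M/2$, and let $F$ be the field $[0,p)$. Put $m:=2^{\lceil n/2\rceil}\le p$, $I:=[0,m)$ and $\Delta:=2m$.

\smallskip\emph{Polynomial equations.}
Let $\psi(x_1,\dots,x_a)$ be a formula defining $\cL$ as in Theorem~\ref{TFagin}; we apply it to $w'$, on the domain $I$. Add an $a$-ary auxiliary relation for each subformula of $\psi$. We can then express $\psi$ by equations $P_1=\dots=P_k=0$, where each $P_l$ is an integer polynomial of degree at most $2$ in the atoms. Include the equation $R^2-R=0$ for each auxiliary $R$. Then $w'\in\cL$ if and only if the auxiliary symbols can be interpreted as $F$-valued functions so that every $P_l$ vanishes at every $x\in I^a$.

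Suppose that they can. Extend each relation $R$, including the built-in and letter relations on $I$, to a polynomial $\widehat R$ of degree less than $m$ in each variable. Substituting these in $P_l$ gives a low polynomial $\widehat P_l$ that vanishes on $I^a$. Let $Z(t):=\prod_{s\in I}(t-s)$. Dividing by $Z(x_1),\dots,Z(x_a)$ in turn leaves no remainder, so there are low polynomials $G_{li}$ with
\begin{equation}\label{null}
 \widehat P_l(x)-\sum_{i=1}^aZ(x_i)G_{li}(x)=0,\qquad l=1,\dots,k.
\end{equation}
Fix a circuit, with binary gates $+$, $-$ and $\times$, that computes the left-hand sides of \eqref{null} from the atoms, the $G_{li}(x)$, the $Z(x_i)$ and the constant $1$. The circuit does not depend on $M$.

\smallskip\emph{The formula.}
We introduce auxiliary relations on $[0,M)$ that are intended to be the graphs of the following functions: each $\widehat R$, each $G_{li}$, $Z$, the constant $1$ (as a function of one variable), and the value of each gate as a function on $F^a$. They are subjected to these tests.
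\begin{enumerate}
\item[(T1)] The graphs of $Z$, of $1$, and of $\widehat R$ for each built-in or letter relation $R$, are correct.
\item[(T2)] For each $\widehat R$ and $G_{li}$, and each axis-parallel line in its domain, the restriction to the line is the graph of a low polynomial.
\item[(T3)] For each gate and each line of $F^a$ parallel to the first axis, the restrictions of the gate and its two inputs are graphs of functions, and these are related as the gate prescribes. The output gates are zero on each such line.
\end{enumerate}
A single test, on a single line in the case of (T2) and (T3), is a property of at most three relations on $[0,M)$, each of arity at most $3$, and can be decided in time polynomial in $M$. These properties come from a finite list that does not depend on $g$ or $\cL$. So Theorem~\ref{TFagin} expresses each of them by a formula with at most $c_0$ variables, where $c_0$ is absolute.

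To impose one test on all lines in a given direction, take a copy of its formula with new auxiliary symbols. Substitute the appropriate graphs, treat the coordinates that specify the line as further variables, and add these variables as arguments to the new symbols. Let $\varphi$ be the conjunction of all the resulting formulas and those for (T1). If $w'\in\cL$, use the true graphs, reading the arguments of the functions modulo $p$. Every test is passed, which proves (i).

\smallskip\emph{Soundness.}
Put $c:=c_0+2$, and suppose that $\varphi$ fails for a proportion less than $M^{-c}$ of all tuples. A failed test makes its formula false for a proportion at least $M^{-c_0}$ of the values of its own variables. Since $p>M/2$, it follows that (T1) holds, and that each other test fails on a proportion $O(M^{-2})$ of its lines. Here implicit constants may depend on $\cL$.

Turn each supposed graph into an $F$-valued function by using the value $0$ wherever it does not specify exactly one value in $F$. For large $M$, Lemma~\ref{Llow} shows that each $G_{li}$, and each $\widehat R$ with $R$ auxiliary, differs from a low polynomial on a proportion $O(M^{-2})$ of its domain. Replace these functions by those polynomials. The variables in each atom are distinct, so a uniformly random $x\in F^a$ gives each atom a uniformly random argument. By (T3), the equations \eqref{null} therefore hold for all but a proportion $O(M^{-2})$ of $x\in F^a$. Their left-hand sides are polynomials of total degree $O(m)=o(p)$, so they vanish identically. Hence every $\widehat P_l$ vanishes on $I^a$, and $w'\in\cL$. This proves (ii).
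\end{proof}

\end{document}
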